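\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title[Circle averages in every polygon]{Circle averages and equidistribution of rays in every polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every polygon, rational or not, the circles of light emitted by a point source equidistribute along a set of radii of density 1, for all sources outside a set of Hausdorff dimension 0. In every irrational polygon, again outside a set of sources of dimension 0, almost every ray equidistributes in phase space. Both results come from an estimate that has no exceptional sources: the light from any disc of small radius $r$ is close to equidistributed, on average, by time $\exp(|\log r|^7)$. The results hold on all flat surfaces with cone points and need no Diophantine condition. MSC classes: 37C83, 37A25, 37A10, 37E35
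\end{abstract}
\maketitle

A lamp flashes at a point of a polygonal room with mirrored walls. At time $t$ the light occupies a circle of radius $t$, cut into many short arcs and folded into the room. Boshernitzan and Monteil asked how such circles are distributed (see \cite{CH} and \cite{Mon}). Chaika and Hubert \cite{CH} proved that on almost every translation surface they equidistribute along a set of radii of density 1. Their proof deforms the surface by $SL_2(\R)$ and uses unique ergodicity. Neither tool is available for a polygon with irrational angles, and these polygons are our main subject.

A \emph{flat surface} $M$ is a closed connected oriented surface with a Euclidean metric of area 1 that has a finite set $\Sigma$ of cone points. The cone angles are arbitrary. We call $M$ \emph{irrational} if its group of rotational holonomies is infinite. Let $SM$ be the unit tangent bundle of $M\setminus\Sigma$, let $\mu$ be its Liouville probability measure and let $F^t$ be the geodesic flow. In a flat chart we write a vector as $(x,\theta)$, and $d\theta$ always has total mass 1.

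The double of a polygon is a flat surface after scaling, and the billiard flow is a factor of its geodesic flow. The double is irrational as soon as one angle of the polygon is an irrational multiple of $\pi$. So all the results below apply to billiards.

\begin{defin}
We say $M$ is \emph{weakly illuminated by circles from $p$} if there is a set $\cT_p\subset[0,\infty)$ of density 1 so that
\begin{equation}\label{eq:illuminate}
\lim_{t\to\infty,\ t\in\cT_p}\int f(F^t(p,\theta))\,d\theta=\int f\,d\mu
\end{equation}
for all bounded continuous functions $f$ on $SM$.
\end{defin}

This is the notion of \cite{CH}, stated for one source at a time, with functions that may also depend on the direction.

\begin{thm}\label{thm:circles}
Every flat surface $M$ is weakly illuminated by circles from every point outside a set $E$ of Hausdorff dimension 0. In fact $E$ has Hausdorff measure 0 for the gauge $|\log r|^{-11}$. If $M$ is irrational and $p\notin E$, then \eqref{eq:illuminate} also holds for the average over any arc of directions.
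\end{thm}

For example, the theorem applies to almost every point of any segment, and of any self-similar Cantor set. Kang and Knill \cite{KK} conjecture that circles become dense in all convex polygons. We obtain a weak form of this:

\begin{cor}
If $p\notin E$ and $\epsilon>0$, then the circle of radius $t$ about $p$ is $\epsilon$-dense in $M$ for a set of $t$ of density 1.
\end{cor}

Chaika and Hubert also show that typical directional flows are disjoint, so that rays leaving one point become independent. Here is a version for irrational tables.

\begin{cor}\label{cor:tuples}
Let $M$ be irrational and $p\notin E$. For every $k$ and every bounded continuous function $\Phi$ on $(SM)^k$,
$$\frac1T\int_0^T\Phi\big(F^t(p,\theta_1),\dots,F^t(p,\theta_k)\big)\,dt\longrightarrow\int\Phi\,d\mu^k\quad\text{in }L^1(d\theta_1\cdots d\theta_k).$$
\end{cor}

In a rational polygon, the theorem of Kerckhoff, Masur and Smillie \cite{KMS} shows that almost every ray from any given point equidistributes in the table. Our second theorem is an irrational counterpart.

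\begin{thm}\label{thm:rays}
Let $M$ be irrational. For every $p$ outside a set of Hausdorff dimension 0, and for almost every $\theta$,
$$\lim_{T\to\infty}\frac1T\int_0^Tf(F^t(p,\theta))\,dt=\int f\,d\mu$$
for all bounded continuous functions $f$ on $SM$.
\end{thm}

Both theorems come from an estimate for small sources, which needs some terminology.

\begin{defin}
A vector is \emph{regular} if its geodesic never meets $\Sigma$. An \emph{observable} is a Borel function $f$ on the regular vectors, with $\int f\,d\mu=0$, so that each function $t\mapsto f(F^tv)$ is $C^2$ and is bounded by 1 together with its first two derivatives. A \emph{flat disc} is a Euclidean disc embedded in $M\setminus\Sigma$ by a local isometry. An integer $n$ is \emph{admissible} if $n=0$ or if $M$ is irrational.
\end{defin}

\begin{thm}\label{thm:discs}
Let $n$ be admissible. There is $C=C(M,n)$ so that for every flat disc $D$ of radius $r\le 1/e$, every observable $f$ and every $T\ge e$,
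$$\frac1T\int_0^T\Big|\frac1{|D|}\int_D\int f(F^t(x,\theta))e^{-in\theta}\,d\theta\,dx\Big|^2dt\le C\,\frac{|\log r|^{1/2}}{(\log T)^{1/12}}.$$
\end{thm}

What matters is that the bound is logarithmic in $r$ and uniform in the position of $D$. With a power of $1/r$ in its place, our argument would not give Theorem \ref{thm:circles} even for Lebesgue almost every source. We have not optimized the exponents. We do not know whether the exceptional sets of sources are empty for irrational polygons, and we do not remove the exceptional radii (see Appendix \ref{app:questions}).

Ergodicity of the billiard flow was proved for a dense $G_\delta$ set of polygons in \cite{KMS} and for explicit examples by Vorobets \cite{Vo}. Chaika and Forni \cite{CF} proved weak mixing for a dense $G_\delta$ set. Two recent preprints of OpenAI \cite{OA1,OA2} prove ergodicity and weak mixing for every irrational triangle, using the Fourier analysis on flat surfaces of Forni and Moll \cite{FM}.

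These results concern Liouville almost every orbit. Ergodicity gives Theorem \ref{thm:rays} for Lebesgue almost every $p$, but it does not control smaller families of orbits. Such families can be atypical: in a right triangle almost every orbit perpendicular to a leg is periodic \cite{CHK}. Weak mixing does not directly control circles either, because pairs of rays with a common source form a null set, an obstacle already noted in \cite{CH}. To our knowledge, Theorems \ref{thm:circles}, \ref{thm:rays} and \ref{thm:discs} were not known for any irrational polygon.

\subsection{Organization of the paper}
Section \ref{sect:background} recalls the background, including an energy inequality from \cite{OA1,OA2}. In Section \ref{sect:reduction} we deduce Theorems \ref{thm:circles} and \ref{thm:rays} from Theorem \ref{thm:discs}. The main new step is in Section \ref{sect:criterion}. Although $SL_2(\R)$ does not deform an irrational surface, it does deform the Dirichlet form on $SM$. We show that the resolvent of the deformed form is superharmonic on the hyperbolic plane, and that its Laplacian controls a weak norm of the source. This computation is in the spirit of Forni's variational formulas for the Hodge norm \cite{Fo1,Fo2}. In Section \ref{sect:proof} we apply it to prove Theorem \ref{thm:discs}.

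\section{Background}\label{sect:background}

We write $P\lesssim Q$ if $P\le CQ$, where $C$ may depend on $M$ and $n$. Norms and inner products without subscripts are those of $L^2(\mu)$, and inner products are linear in the first variable. See \cite{MT} for background on billiards.

\subsection{Flat surfaces}
The vector fields
$$X=\cos\theta\,\partial_{x_1}+\sin\theta\,\partial_{x_2},\qquad Y=-\sin\theta\,\partial_{x_1}+\cos\theta\,\partial_{x_2}$$
are defined on all of $SM$. They commute and preserve $\mu$. The flow of $X$ is $F^t$, and we write $H^b$ for the flow of $Y$. Both are defined almost everywhere. Let $R_\alpha(x,\theta)=(x,\theta+\alpha)$. At each point of $M\setminus\Sigma$ all but countably many vectors are regular, and $F^t$ is a continuous flow on the set of regular vectors.

For $\xi\in\R^2$ let $v+\xi$ be the image of $v$ under the time 1 map of $\xi_1X+\xi_2Y$. It is defined unless the corresponding segment meets $\Sigma$. A compact convex set $K\subset\R^2$ containing 0 is \emph{clear at $v$} if $v+\xi$ is defined for all $\xi\in K$. In that case $K$ is isometrically immersed in $M\setminus\Sigma$, and so
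\begin{equation}\label{eq:clear}
(v+\xi)+(\xi'-\xi)=v+\xi'\qquad\text{for all }\xi,\xi'\in K.
\end{equation}

\begin{lem}\label{lem:clear}
The set of $v$ at which $K$ is not clear has measure $\lesssim\operatorname{area}(K)$. In particular $F^tH^bv=H^bF^tv$ outside a set of measure $\lesssim|tb|$.
\end{lem}

\begin{proof}
If $K$ is not clear at $v$, then for some $\xi\in K$ the segment given by $\xi$ first meets $\Sigma$ at its endpoint. The vector $v$ is determined by $\xi$ and by the angle $\beta$ at which this segment, run backwards, leaves $\Sigma$. Unfold along the segment. The base point of $v$ has polar coordinates $(|\xi|,\beta)$, and its direction is $\beta+\pi-\arg\xi$. So the map $(\beta,\xi)\mapsto v$ pulls $\mu$ back to $d\beta\,d\xi/2\pi$. The total range of $\beta$ is the sum of the cone angles. For the last claim take $K$ to be a rectangle.
\end{proof}

\subsection{Fourier modes}
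A function $u$ on $SM$ has \emph{mode $n$} if $u\circ R_\alpha=e^{in\alpha}u$ for all $\alpha$. We write $u_n$ for the component of $u$ of mode $n$, and $\Pi_nu=\sum_{j>n}u_j$. Let $|\nabla u|^2=|Xu|^2+|Yu|^2$. If $u_n=w(x)e^{in\theta}$ in a chart, then $|\nabla u_n|$ is the length of the Euclidean gradient of $w$.

Let $\cW$ be the completion of $C_c^\infty(SM)$ in the norm $(\|u\|^2+\|\nabla u\|^2)^{1/2}$. Rotations act isometrically on $\cW$. By mollification in charts, $\cW$ contains every compactly supported $u\in L^2$ whose distributional derivatives $Xu$ and $Yu$ are in $L^2$. For $\lambda\in\R$ put $X_\lambda=X-i\lambda$. The operators $X_\lambda$ and $Y$ are skew-symmetric on $\cW$, and integration by parts gives
\begin{equation}\label{eq:commute}
\ip{X_\lambda u}{Yw}=\ip{Yu}{X_\lambda w}\qquad\text{for all }u,w\in\cW.
\end{equation}

\begin{lem}\label{lem:energy}
Let $u\in\cW$ and $\lambda\in\R$. Put $e_j=\frac14\|\nabla u_j\|^2$ and $Q_j=\re\ip{X_\lambda u}{-i\Pi_jYu}$. Then for all $j\in\Z$,
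\begin{align}
e_j&\le 2Q_j+\lambda^2\|u_{j+1}\|^2,\label{eq:flux}\\
e_{j-1}-2e_j+e_{j+1}&\ge\re\ip{(X_\lambda u)_j}{(Xu)_j}-Q_{j-1}-Q_j.\label{eq:convex}
\end{align}
\end{lem}

Inequality \eqref{eq:flux} is the coefficient estimate of \cite{OA2}, and \eqref{eq:convex} comes from the same identities. The method goes back to Guillemin and Kazhdan \cite{GK}. We give the proof in Appendix \ref{app:energy}.

For a flat disc $D$ of radius $r$, let $\sigma_D=|D|^{-1}\one_D(x)e^{in\theta}$. The average in Theorem \ref{thm:discs} is $\ip{f\circ F^t}{\sigma_D}$. The functions $\sigma_D$ and $\sigma_D\circ H^b$ have $L^1$ norm 1, and for $|b|<r$ they agree over the concentric disc of radius $r-|b|$. So for all $b$,
\begin{equation}\label{eq:shift}
\|\sigma_D\circ H^b-\sigma_D\|_1\le4|b|/r.
\end{equation}

\subsection{Three facts from analysis}
\begin{itemize}
\item (Frostman's lemma \cite[Section II]{Ca}.) A Borel subset of the plane with positive Hausdorff measure for a gauge $\omega$ contains a compact set carrying a nonzero finite measure $\nu$, so that every disc of small radius $r$ has $\nu$-measure at most $\omega(r)$.
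\item (M.~Riesz's theorem \cite[Chapter VII]{Zy}, applied on each fiber.) For $1<q\le2$, the norm of $\Pi_n$ on $L^q(\mu)$ is $\lesssim(q-1)^{-1}$.
\item (Trudinger's inequality \cite{Tr}.) For $w\in H^1(M)$ and $q\ge2$,
\begin{equation}\label{eq:trudinger}
\Big\|w-\int_Mw\Big\|_q\lesssim\sqrt q\,\|\nabla w\|_2.
\end{equation}
This applies because $M$ is bi-Lipschitz to a smooth closed surface.
\end{itemize}

\section{Theorem \ref{thm:discs} implies Theorems \ref{thm:circles} and \ref{thm:rays}}\label{sect:reduction}

We pass from discs to points by comparing concentric discs. Fix an admissible $n$ and a finite measure $\nu$ carried by a compact subset $Z$ of a flat disc. Assume that every disc of small radius $r$ has $\nu$-measure at most $\omega(r)$. In this section constants may also depend on $\nu$.

Let $f$ be an observable that is continuous on the regular vectors. For $p\in Z$ and small $r$ put
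$$c(t,p)=\int f(F^t(p,\theta))e^{-in\theta}d\theta,\qquad c_r(t,p)=\ip{f\circ F^t}{\sigma_{D(p,r)}}.$$
By dominated convergence the first integral is continuous in $p$, so $c_r\to c$ boundedly as $r\to0$. We use the norms
$$\|c\|_{T,p}^2=\frac1T\int_0^T|c(t,p)|^2dt,\qquad\|c\|_{T,\nu}^2=\int\|c\|_{T,p}^2\,d\nu(p).$$

\begin{prop}\label{prop:compare}
Suppose that $\Lambda\ge T\ge1$ and that $\|f\circ H^b-f\|_1\le\Lambda|b|$ for all $b$. Then for all $r$ below a bound depending only on $M$ and $\nu$,
$$\|c_r-c_{r/2}\|_{T,\nu}^2\lesssim r^2+\omega(r)\Big(1+\frac{\min(\Lambda,r^{-2})}T\,|\log r|\Big).$$
\end{prop}

\begin{proof}
As in \cite{OA1}, we smooth and then cut off near $\Sigma$. Let $\delta=r^2$ and $\Lambda'=\min(\Lambda,1/\delta)$. Let $\psi$ be a smooth probability density on $[-\delta,\delta]$ with $\|\psi'\|_1\lesssim1/\delta$. Let $\chi:M\to[0,1]$ be smooth, with $|\nabla\chi|\lesssim1/\delta$, equal to 0 within distance $2\delta$ of $\Sigma$ and to 1 beyond distance $3\delta$. Fix a smooth $\zeta:\R\to[0,1]$ that is 1 on $[-1,2]$ and 0 outside $[-2,3]$. Put
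$$I(t,v)=\int\psi(b)f(F^tH^bv)\,db,\qquad u(t,v)=\zeta(t/T)\,\chi(v)\,I(t,v).$$

\noindent
\textit{Step 1:} We have $\int\|\nabla u_n(t)\|^2dt\lesssim T+\Lambda'|\log\delta|$.

At distance more than $\delta$ from $\Sigma$, \eqref{eq:clear} gives $I(t,F^{t'}v)=I(t+t',v)$ for small $t'$. So $XI=\partial_tI$ there. Also
$$YI(t)=-\int\psi'(b)\,\big(f\circ F^t\circ H^b-f\circ F^t\big)\,db.$$
For $|t|\le3T$ the difference in the integrand has $L^1$ norm $\lesssim\min(\Lambda\delta,1)$, by Lemma \ref{lem:clear}. Thus
$$\|Yu(t)\|_\infty\lesssim1/\delta,\qquad\|Yu(t)\|_1\lesssim\Lambda',\qquad\|\partial_tu\|_\infty\lesssim1.$$
The function $h=(X-\partial_t)u$ is $O(1/\delta)$ within distance $3\delta$ of $\Sigma$, and is $O(1/T)$ elsewhere.

The Fourier transform $\hat u(\lambda)=(2\pi)^{-1/2}\int e^{-i\lambda t}u(t)\,dt$ lies in $\cW$, and $X_\lambda\hat u(\lambda)=\hat h(\lambda)$. Apply \eqref{eq:flux} to it and integrate in $\lambda$. By Plancherel's theorem,
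$$\int\|\nabla u_n(t)\|^2dt\lesssim T+\int_{-2T}^{3T}|\ip{h(t)}{\Pi_nYu(t)}|\,dt.$$
The projection $\Pi_n$ is a contraction in $L^2$ of each fiber. So the fibers within distance $3\delta$ of $\Sigma$ contribute $\lesssim\delta^2\cdot\delta^{-2}=1$ to the inner product. For the other fibers we use Riesz's theorem with $q=1+1/|\log\delta|$. They contribute
$$\lesssim\frac1T\|\Pi_nYu(t)\|_q\lesssim\frac{|\log\delta|}T\,\|Yu(t)\|_1^{1/q}\,\|Yu(t)\|_\infty^{1-1/q}\lesssim\frac{\Lambda'|\log\delta|}T.$$
This proves Step 1.

\noindent
\textit{Step 2:} We compare the two discs.

For small $r$ we have $\chi=1$ within distance $r$ of $Z$. So for $p\in Z$ and $0\le t\le T$, \eqref{eq:shift} gives
$$c_r(t,p)-c_{r/2}(t,p)=\ip{u(t)}{\sigma_{D(p,r)}-\sigma_{D(p,r/2)}}+O(\delta/r).$$
By the Poincar\'e inequality in a disc, the squared modulus of the inner product is $\lesssim\int_{D(p,r)}|\nabla u_n(t)|^2$. By Fubini's theorem, the integral of this with respect to $\nu$ is at most $\omega(r)\|\nabla u_n(t)\|^2$. Now apply Step 1.
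\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circles} assuming Theorem \ref{thm:discs}]
Choose countably many functions in $C_c^\infty(SM)$ whose span is dense in $C_0(SM)$. Subtract their means and rescale them to be observables. Let $f$ be one of them and let $n$ be admissible. The set $E(f,n)$ of points $p$ for which $\|c\|_{T,p}$ does not tend to 0 is Borel. Suppose that it has positive measure for the gauge $\omega(r)=|\log r|^{-11}$. Frostman's lemma gives a nonzero $\nu$ as above, carried by $E(f,n)$.

Let $T=2^k$ with $k$ large, and let $J=\lceil k^{1/7}\rceil$. Since $Yf$ is bounded, Proposition \ref{prop:compare} applies with $\Lambda=T$. It gives
$$\|c-c_{2^{-J}}\|_{T,\nu}\le\sum_{j\ge J}\|c_{2^{-j}}-c_{2^{-j-1}}\|_{T,\nu}\lesssim\sum_{j\ge J}j^{-5}\lesssim k^{-4/7}.$$
The squares of these numbers are summable in $k$. So $\|c-c_{2^{-J}}\|_{2^k,p}\to0$ for $\nu$-almost every $p$. By Theorem \ref{thm:discs},
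$$\|c_{2^{-J}}\|^2_{2^k,p}\lesssim k^{1/14-1/12}=k^{-1/84}$$
for every $p\in Z$. Since $\|c\|_{T,p}^2\le2\|c\|^2_{2^k,p}$ when $2^{k-1}\le T\le2^k$, we get $\|c\|_{T,p}\to0$ for $\nu$-almost every $p$. This is a contradiction.

Let $E$ be the union of $\Sigma$ and all the sets $E(f,n)$, and let $p\notin E$. We finish as in \cite{CH}. List the functions $c$ belonging to the pairs $(f,n)$ as $c^{(1)},c^{(2)},\dots$. The Ces\`aro averages of $\sum_i2^{-i}|c^{(i)}(t,p)|^2$ tend to 0, so this sum tends to 0 along a set $\cT_p$ of density 1. The case $n=0$ says that along $\cT_p$ the distribution of $F^t(p,\theta)$ converges vaguely to $\mu$. Since $\mu$ is a probability measure, \eqref{eq:illuminate} follows. If $M$ is irrational, then all $n$ are admissible and the distribution of $(\theta,F^t(p,\theta))$ converges to $d\theta\times\mu$. This gives the statement about arcs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tuples}]
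As $D$ and $n$ vary, the functions $\sigma_D$ span a dense subspace of $L^2(\mu)$. So Theorem \ref{thm:discs} shows that $F^t$ is weakly mixing, and $\mu^k$ is ergodic for the product flow. We may assume $\int\Phi\,d\mu^k=0$. Let $\Phi_S$ be the average of $\Phi$ along the product flow over the time interval $[0,S]$. It is bounded and continuous on $k$-tuples of regular vectors. The modulus of the average in the corollary is at most the corresponding average of $|\Phi_S|$, plus $O(S/T)$. Along $\cT_p$, the distribution of $(F^t(p,\theta_i))_{i\le k}$ converges to $\mu^k$. So the upper limit of the $L^1$ norms in question is at most $\int|\Phi_S|\,d\mu^k$. This tends to 0 as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rays} assuming Theorem \ref{thm:discs}]
Consider functions $w(x)e^{ij\theta}$, where $w$ is smooth, compactly supported in a flat disc, radial, and constant near the center. Countably many of them span a dense subspace of $C_0(SM)$. So it suffices to treat one of them. Let $f$ be this function minus its mean, and let $S_Tf=\frac1T\int_0^Tf\circ F^t\,dt$. Constants may now depend on $f$.

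The function $w(x)e^{ij\theta}$ is a superposition of functions $\sigma_D$ with radii bounded below. So Theorem \ref{thm:discs} gives
$$\|S_Tf\|^2\le\frac2T\int_0^T|\ip{f\circ F^t}{f}|\,dt\lesssim(\log T)^{-1/24}.$$
For $T'\ge T$ we have $S_{T'}f=S_{T'}S_{\sqrt T}f+O(T^{-1/2})$. By the maximal ergodic theorem in $L^2$,
\begin{equation}\label{eq:maximal}
\Big\|\sup_{T'\ge T}|S_{T'}f|\Big\|\lesssim(\log T)^{-1/48}.
\end{equation}

Consider the Borel set of $p$ for which $S_Tf(p,\theta)$ fails to tend to 0 for a set of $\theta$ of positive measure. Suppose it has positive dimension. Then it carries a nonzero $\nu$ as above, with $\omega(r)=r^\alpha$ and $0<\alpha<1$. Put
$$\beta=(1+\alpha/4)^{1/2},\qquad T_i=\exp(\beta^i),\qquad W_i=\sup_{T_i\le T'\le T_{i+1}}|S_{T'}f|.$$
The function $W_i$ is bounded and continuous on the regular vectors. It satisfies $|W_i\circ F^t-W_i|\lesssim|t|/T_i$. Lemma \ref{lem:clear}, applied to a rectangle of length $T_{i+1}$, gives $\|W_i\circ H^b-W_i\|_1\lesssim T_{i+1}|b|$.

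Convolve $W_i$ along the flow with a fixed smooth probability density on $[0,1]$, and subtract the mean. Up to a constant factor independent of $i$, the result is a continuous observable. We apply Proposition \ref{prop:compare} to it with $n=0$, $T=T_{i-1}$ and $\Lambda\lesssim T_{i+1}=T^{1+\alpha/4}$. Treating the cases $r^{-2}\le T$ and $r^{-2}>T$ separately, we see that $\min(\Lambda,r^{-2})/T\lesssim r^{-\alpha/2}$. So $\|c_r-c_{r/2}\|^2_{T,\nu}\lesssim r^{\alpha/3}$. We telescope from $J=\lceil(\log T)^{1/7}\rceil$ and use Theorem \ref{thm:discs} as before. This gives
$$\|c\|_{T,\nu}^2\lesssim2^{-\alpha J/3}+(\log T)^{-1/84}\lesssim\beta^{-i/84}.$$
On the other hand, for $0\le t\le T$ we have
$$c(t,p)=\int W_i(p,\theta)\,d\theta-\int W_i\,d\mu+O(T_{i-1}/T_i).$$
With \eqref{eq:maximal} we obtain $\iint W_i\,d\theta\,d\nu\lesssim\beta^{-i/168}$. This is summable in $i$. So $W_i\to0$ almost everywhere for $\nu\times d\theta$, which is a contradiction.
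\end{proof}

\section{An equidistribution criterion}\label{sect:criterion}

The goal of this section is Proposition \ref{prop:criterion}. It says that if a source is bounded in a rescaled $H^{-1}$ norm over many scales, then it is small in the rescaled $H^{-2}$ norm at most of those scales.

Fix $\lambda\in\R$. For $y>0$ put
$$A=y^{-1/2}X_\lambda,\qquad B=y^{1/2}Y,\qquad\partial_\pm=A\pm iB,\qquad\cE_y(u)=\|Au\|^2+\|Bu\|^2.$$
This rescaling stands in for the Teichm\"uller flow. By \eqref{eq:commute}, for $u,w\in\cW$,
\begin{equation}\label{eq:partial}
\ip{\partial_\pm u}{\partial_\pm w}=\ip{Au}{Aw}+\ip{Bu}{Bw},\qquad\ip{\partial_-u}{w}=-\ip{u}{\partial_+w}.
\end{equation}

\begin{defin}
A \emph{test function} is a function $\varphi\in\cW$ with $X\varphi,Y\varphi\in\cW$. For $\sigma\in L^2(\mu)$, let $\cN_\sigma(y,\lambda)$ be the smallest number so that every test function satisfies
$$|\ip{\sigma}{\varphi}|\le\cN_\sigma(y,\lambda)\big(\|\varphi\|+\|\partial_+\varphi\|+\|\partial_+^2\varphi\|\big).$$
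\end{defin}

As a supremum of continuous functions, $\cN_\sigma$ is Borel.

\begin{prop}\label{prop:criterion}
Let $\sigma\in L^2(\mu)$ have mode $n$. Let $\ell\ge2$ and $e^{-\ell}\le m\le1$. Assume that
\begin{equation}\label{eq:hyp}
|\ip{\sigma}{u}|^2\le\Gamma\big(\cE_y(u)+m\|u\|^2\big)\qquad\text{for all }u\in\cW\text{ and }y\le e^{1-\ell}.
\end{equation}
Then
$$\frac1\ell\int_\ell^{2\ell}\cN_\sigma(e^{-s},\lambda)^2\,ds\lesssim(1+\lambda^2)\,\Gamma\Big(m+\frac1{m\ell}\Big).$$
\end{prop}

For the proof we add a shear. For $(a,y)$ in the upper half plane let
$$q_{a,y}(u)=y^{-1}\|(X_\lambda+aY)u\|^2+y\|Yu\|^2+m\|u\|^2.$$
These Hermitian forms are bounded and coercive on $\cW$, and they depend smoothly on $(a,y)$. So
\begin{equation}\label{eq:green}
G(a,y)=\max_{u\in\cW}\big(2\re\ip{\sigma}{u}-q_{a,y}(u)\big)
\end{equation}
is a smooth function. It is the square of the norm of $\sigma$ dual to $q_{a,y}$. Let $g=g_y$ be the maximizer at $(0,y)$. Then
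\begin{equation}\label{eq:euler}
\ip{\sigma}{u}=\ip{\partial_+g}{\partial_+u}+m\ip{g}{u}\quad(u\in\cW),\qquad G(0,y)=\cE_y(g)+m\|g\|^2.
\end{equation}
Define
$$\gamma(y)=\min_{w\in\cW}\big(\|\partial_+g-\partial_-w\|^2+m\|w\|^2\big).$$

\begin{lem}\label{lem:super}
At $(0,y)$ we have $y^2(G_{aa}+G_{yy})\le-\gamma(y)$.
\end{lem}

\begin{proof}
Let $\|\cdot\|_*$ be the norm dual to $q=q_{0,y}$. Differentiating the inverse of a family of forms twice, in either coordinate, gives
$$G''=-q''(g,g)+2\|q'(g,\cdot)\|_*^2.$$
At $(0,y)$ we have $y^2(\partial_a^2+\partial_y^2)q=2\cE_y$. The first derivatives are
\begin{align*}
P_1(w)&:=y\,\partial_yq(g,w)=-\ip{Ag}{Aw}+\ip{Bg}{Bw},\\
P_2(w)&:=y\,\partial_aq(g,w)=\ip{Ag}{Bw}+\ip{Bg}{Aw}.
\end{align*}
Observe that $-P_1(w)\pm iP_2(w)=\ip{\partial_\pm g}{\partial_\mp w}$. By the parallelogram law,
$$y^2(G_{aa}+G_{yy})=-2\cE_y(g)+\|\ip{\partial_+g}{\partial_-\,\cdot\,}\|_*^2+\|\ip{\partial_-g}{\partial_+\,\cdot\,}\|_*^2.$$
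By \eqref{eq:partial}, the first squared norm equals
$$\max_{w\in\cW}\big(2\re\ip{\partial_+g}{\partial_-w}-\|\partial_-w\|^2-m\|w\|^2\big)=\cE_y(g)-\gamma(y).$$
In the same way the second is at most $\cE_y(g)$.
\end{proof}

A small shear is close to a rotation, and a rotation only multiplies $\sigma$ by a constant. This lets us discard the derivative in $a$.

\begin{lem}\label{lem:rotation}
For $y\le1$ we have $y^2G_{aa}(0,y)\ge-8y^{3/2}(1+\lambda^2)\,G(0,y)/m$.
\end{lem}

\begin{proof}
Write $a=\tan\alpha$ and $u=e^{-in\alpha}g\circ R_\alpha$. Then $\ip{\sigma}{u}=\ip{\sigma}{g}$. We have
\begin{align*}
X(g\circ R_\alpha)&=(\cos\alpha\,Xg-\sin\alpha\,Yg)\circ R_\alpha,\\
Y(g\circ R_\alpha)&=(\sin\alpha\,Xg+\cos\alpha\,Yg)\circ R_\alpha.
\end{align*}
It follows that
$$q_{a,y}(u)=\frac1y\big\|(\sqrt{1+a^2}\,X-i\lambda)g\big\|^2+\frac y{1+a^2}\|(aX+Y)g\|^2+m\|g\|^2.$$
By \eqref{eq:green}, $G(a,y)\ge2\re\ip{\sigma}{g}-q_{a,y}(u)$, with equality at $a=0$. Comparing second derivatives there,
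$$G_{aa}(0,y)\ge-\frac2y\re\ip{X_\lambda g}{Xg}-2y\|Xg\|^2+2y\|Yg\|^2.$$
By \eqref{eq:euler}, $\|X_\lambda g\|^2\le yG$ and $\|g\|^2\le G/m$. So $\|Xg\|^2\le2(1+\lambda^2)G/m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
\textit{Step 1:} We have $\int_\ell^{2\ell}\gamma(e^{-s})\,ds\lesssim(1+\lambda^2)\Gamma$.

Let $\tilde G(s)=G(0,e^{-s})$, so that $y^2G_{yy}=\tilde G''+\tilde G'$. For $s\ge\ell-1$, \eqref{eq:hyp} says that $0\le\tilde G\le\Gamma$. For these $s$, Lemmas \ref{lem:super} and \ref{lem:rotation} give
$$0\le\gamma(e^{-s})\le-\tilde G''(s)-\tilde G'(s)+8e^{-3s/2}(1+\lambda^2)\Gamma/m.$$
Take a nonnegative smooth function that is 1 on $[\ell,2\ell]$ and 0 outside $[\ell-1,2\ell+1]$, with first two derivatives bounded independently of $\ell$. Multiply by it and integrate by parts. Its derivatives are supported on two unit intervals, so the terms in $\tilde G$ contribute $\lesssim\Gamma$. The last term contributes $\lesssim(1+\lambda^2)\Gamma$, because $m\ge e^{-\ell}$.

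\noindent
\textit{Step 2:} For $y\le e^{-\ell}$ we have $\cN_\sigma(y,\lambda)^2\le\gamma(y)/m+m\Gamma$.

Let $w$ attain the minimum $\gamma(y)$ and let $\varphi$ be a test function. By \eqref{eq:euler} and \eqref{eq:partial},
$$\ip{\sigma}{\varphi}=\ip{\partial_+g-\partial_-w}{\partial_+\varphi}-\ip{w}{\partial_+^2\varphi}+m\ip{g}{\varphi}.$$
Here $\|\partial_+g-\partial_-w\|^2\le\gamma(y)$, $\|w\|^2\le\gamma(y)/m$ and $\|mg\|^2\le m\Gamma$.

The two steps together prove the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:discs}}\label{sect:proof}

Put $L=|\log r|\ge1$ and $\ell=\log T$. The left side of the inequality in Theorem \ref{thm:discs} is at most 1. So we may assume that $\ell$ is large and that $L\le\ell^{1/6}$. Let
$$\sigma=\sigma_D-\int\sigma_D\,d\mu,\qquad\rho=|\sigma_D|.$$
Then $\sigma$ has mode $n$ and $|\sigma|\le\rho+1$. For $n=0$ we have $\sigma=\rho-1$. We first check the hypothesis of Proposition \ref{prop:criterion}, and then approximate $f\circ F^t$ by test functions.

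\subsection{Two Poincar\'e inequalities}

\begin{lem}\label{lem:log}
For all $u\in\cW$ we have $|\ip{\sigma}{u}|^2\lesssim L\|\nabla u_n\|^2$.
\end{lem}

\begin{proof}
Let $q=2L$. The norm of $\rho$ in the dual of $L^q$ is $|D|^{-1/q}\le e$. For $n=0$ the lemma now follows from \eqref{eq:trudinger} applied to $u_0$.

Let $n\ne0$. We apply \eqref{eq:trudinger} to $|u_n|$, which is a function on $M$ with gradient at most $|\nabla u_n|$. It remains to show that $\|u_n\|\lesssim\|\nabla u_n\|$. If this fails, there is a sequence of functions of mode $n$ in $\cW$, of norm 1, whose gradients tend to 0. By \eqref{eq:trudinger} their moduli tend to 1 in $L^2$. By Rellich's theorem a subsequence converges locally in $L^2$. In every flat disc the limit is a nonzero constant times $e^{in\theta}$. So the $n$-th power of every rotational holonomy is trivial, which is impossible because $M$ is irrational.
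\end{proof}

\begin{lem}\label{lem:twisted}
Let $N$ be a positive integer and $y\le1/N$. For all $u\in\cW$ and $\lambda\in\R$,
$$\|\nabla u_n\|^2\lesssim N^2\cE_y(u)+\lambda^2\|u\|^2/N.$$
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{lem:energy} and write $\cE=\cE_y(u)$. For all $j$ we have $|Q_j|\le\|X_\lambda u\|\|Yu\|\le\cE/2$. Let $1\le k\le N$. Multiply \eqref{eq:convex} by $\max(k-|j-n|,0)$ and sum over $j$. This gives
$$2e_n\le e_{n-k}+e_{n+k}+k^2\cE+k\|X_\lambda u\|\|Xu\|.$$
By \eqref{eq:flux}, $e_j\le\cE+\lambda^2\|u_{j+1}\|^2$. Averaging over $k=1,\dots,N$, we get
$$2e_n\le(N^2+2)\cE+\lambda^2\|u\|^2/N+N\|X_\lambda u\|\|Xu\|.$$
Finally $\|Xu\|\le\|X_\lambda u\|+|\lambda|\|u\|$ and $\|X_\lambda u\|^2\le y\cE\le\cE/N$. So the last term is at most $\cE+N^2\cE+\lambda^2\|u\|^2/N$.
\end{proof}

Take $N=\lceil\ell^{1/6}\rceil$ and $m=N^{-3}$. By the two lemmas, \eqref{eq:hyp} holds with $\Gamma\lesssim(1+\lambda^2)LN^2$. So Proposition \ref{prop:criterion} gives, for every $\lambda$,
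\begin{equation}\label{eq:small}
\frac1\ell\int_\ell^{2\ell}\cN_\sigma(e^{-s},\lambda)^2\,ds\lesssim(1+\lambda^2)^2L\Big(\frac1N+\frac{N^5}\ell\Big)\lesssim(1+\lambda^2)^2L\,\ell^{-1/6}.
\end{equation}
Since 0 is always admissible, the same bound holds with $\rho-1$ in place of $\sigma$.

\subsection{Test functions}
Fix $y\le1$ and $0<\epsilon\le1$. For $\xi\in\R^2$ let
$$\tau_\xi v=v+(y^{-1/2}\xi_1,\,y^{1/2}\xi_2).$$
These maps preserve $\mu$. Let $\Omega$ be the set of $v$ for which $\tau_\xi v$ is defined whenever $|\xi|\le3\epsilon$. This says that an ellipse of area $9\pi\epsilon^2$ is clear at $v$. So by Lemma \ref{lem:clear},
\begin{equation}\label{eq:omega}
\mu(SM\setminus\Omega)\lesssim\epsilon^2,
\end{equation}
uniformly in $y$. (Long orbit segments that stay clear of $\Sigma$ play a similar role in \cite{OA1}.) Let $\kappa$ be a fixed smooth probability density on the unit disc, rescaled to have support in $\{|\xi|\le\epsilon\}$. For $w\in L^2(\mu)$ define
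$$K_\lambda w=\int\kappa(\xi)\,e^{-i\lambda y^{-1/2}\xi_1}\,(\one_\Omega w)\circ\tau_\xi\,d\xi.$$

\begin{lem}\label{lem:test}
For all $w,\sigma'\in L^2(\mu)$ we have $|\ip{K_\lambda w}{\sigma'}|\lesssim\epsilon^{-2}\,\cN_{\sigma'}(y,\lambda)\,\|w\|$.
\end{lem}

\begin{proof}
Let $|\xi|,|\xi'|\le\epsilon$. If one of the vectors $\tau_\xi\tau_{\xi'}v$ and $\tau_{\xi+\xi'}v$ lies in $\Omega$, then \eqref{eq:clear}, applied at that vector, shows that they are equal. So almost everywhere
$$(\one_\Omega w)\circ\tau_\xi\circ\tau_{\xi'}=(\one_\Omega w)\circ\tau_{\xi+\xi'}.$$
Therefore
$$(K_\lambda w)\circ\tau_{\xi'}=\int\kappa(\xi-\xi')\,e^{-i\lambda y^{-1/2}(\xi_1-\xi_1')}\,(\one_\Omega w)\circ\tau_\xi\,d\xi.$$
Differentiate at $\xi'=0$. We find that $AK_\lambda w$ and $BK_\lambda w$ are given by the formula for $K_\lambda w$, with $\kappa$ replaced by $-\partial\kappa/\partial\xi_1$ and $-\partial\kappa/\partial\xi_2$. This can be iterated. So all derivatives of $K_\lambda w$ along $X$ and $Y$ are in $L^2$, and $\|\partial_+^jK_\lambda w\|\lesssim\epsilon^{-j}\|w\|$ for $j=0,1,2$.

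If $\tau_\xi v\in\Omega$ for some $|\xi|\le\epsilon$, then $\tau_{\xi'}v$ is defined for all $|\xi'|\le2\epsilon$. So $K_\lambda w$ vanishes within distance $2\epsilon y^{1/2}$ of $\Sigma$. Thus it has compact support, and it is a test function.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:discs}]
Since $f$ has mean 0, the average to be estimated is $c(t)=\ip{f\circ F^t}{\sigma}$. Let $y=e^{-s}$ with $\ell\le s\le2\ell$. Then $y^{-1/2}\le T$ and $y^{1/2}\le e^{-\ell/2}$. With $\zeta$ as in the proof of Proposition \ref{prop:compare}, put $u(t)=\zeta(t/T)\,f\circ F^t$. Because $f$ is an observable,
\begin{equation}\label{eq:plancherel}
\int(1+\lambda^2)^2\|\hat u(\lambda)\|^2d\lambda\lesssim T.
\end{equation}
Define
$$\varphi(t)=\int\kappa(\xi)\,\big(\one_\Omega\,u(t-y^{-1/2}\xi_1)\big)\circ\tau_\xi\,d\xi.$$
Its Fourier transform in $t$ is $K_\lambda\hat u(\lambda)$. So by Plancherel's theorem and Lemma \ref{lem:test},
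\begin{equation}\label{eq:main}
\int|\ip{\varphi(t)}{\sigma}|^2dt\lesssim\epsilon^{-4}\int\cN_\sigma(y,\lambda)^2\,\|\hat u(\lambda)\|^2d\lambda.
\end{equation}

We now compare $\ip{\varphi(t)}{\sigma}$ with $c(t)$ for $0\le t\le T$. For these $t$ the factor $\zeta$ in $\varphi(t)$ equals 1. By \eqref{eq:clear}, applied at $\tau_\xi v\in\Omega$,
$$\varphi(t,v)=\int\kappa(\xi)\,\one_\Omega(\tau_\xi v)\,f\big(F^tH^{y^{1/2}\xi_2}v\big)\,d\xi.$$
Omitting the factor $\one_\Omega$ changes this by at most $1-\chi(v)$, where $\chi=K_01$ takes values in $[0,1]$. Once that factor is omitted, the inner product with $\sigma$ is $c(t)+O(y^{1/2}/r)$, by \eqref{eq:shift}. So
$$|c(t)-\ip{\varphi(t)}{\sigma}|\lesssim e^{L-\ell/2}+\int(1-\chi)(\rho+1)\,d\mu.$$

The density $\rho$ is very large, so \eqref{eq:omega} alone does not control the last integral. But $\chi$ is itself a test function, and $\int\chi\,d\mu=\mu(\Omega)$. By \eqref{eq:omega} and Lemma \ref{lem:test},
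$$\int(1-\chi)(\rho+1)\,d\mu=2\mu(SM\setminus\Omega)-\ip{\chi}{\rho-1}\lesssim\epsilon^2+\epsilon^{-2}\cN_{\rho-1}(y,0).$$
Combining this with \eqref{eq:main}, we get
\begin{multline*}
\frac1T\int_0^T|c(t)|^2dt\lesssim e^{2L-\ell}+\epsilon^4+\epsilon^{-4}\cN_{\rho-1}(y,0)^2\\
+\frac{\epsilon^{-4}}T\int\cN_\sigma(y,\lambda)^2\,\|\hat u(\lambda)\|^2d\lambda.
\end{multline*}
Neither the left side nor $\hat u$ depends on $y$. Average over $s\in[\ell,2\ell]$, and use \eqref{eq:small} and \eqref{eq:plancherel}. This gives
$$\frac1T\int_0^T|c(t)|^2dt\lesssim e^{2L-\ell}+\epsilon^4+\epsilon^{-4}L\,\ell^{-1/6}.$$
Choose $\epsilon=(L\,\ell^{-1/6})^{1/8}\le1$. Since $1\le L\le\ell^{1/6}$, the right side is $\lesssim L^{1/2}\ell^{-1/12}$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:energy}}\label{app:energy}

We follow the computation in \cite{OA2}. By density we may assume $u\in C_c^\infty(SM)$. The operators $\eta_\pm=\frac12(X\mp iY)$ change the mode by $\pm1$, and the formal adjoint of $\eta_+$ is $-\eta_-$. By \eqref{eq:commute} with $\lambda=0$, we have $\|\eta_\pm u_j\|^2=e_j$. Put
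$$x_j=(Xu)_j=\eta_+u_{j-1}+\eta_-u_{j+1},\qquad k_j=(-iYu)_j=\eta_+u_{j-1}-\eta_-u_{j+1},$$
and $h_j=(X_\lambda u)_j=x_j-i\lambda u_j$. Let
$$J_j=\re\ip{i\lambda u_{j+1}}{\eta_+u_j}=\re\ip{i\lambda u_j}{\eta_-u_{j+1}}.$$
Expanding the inner product gives
$$\re\ip{h_j}{k_j}=e_{j-1}-e_{j+1}-J_{j-1}+J_j.$$
Both $e_j$ and $J_j$ tend to 0 as $j\to\infty$. So summing over all indices larger than $j$ gives
\begin{equation}\label{eq:Q}
Q_j=e_j+e_{j+1}-J_j.
\end{equation}
Since $|J_j|\le\frac12e_j+\frac12\lambda^2\|u_{j+1}\|^2$, this proves \eqref{eq:flux}.

Next observe that
$$J_{j-1}+J_j=\|x_j\|^2-\re\ip{h_j}{x_j},\qquad\|x_j\|^2+\|k_j\|^2=2e_{j-1}+2e_{j+1}.$$
Add \eqref{eq:Q} for $j-1$ and for $j$, and substitute these two identities. We obtain
$$e_{j-1}-2e_j+e_{j+1}=\|k_j\|^2+\re\ip{h_j}{x_j}-Q_{j-1}-Q_j,$$
which proves \eqref{eq:convex}. \qed

\section{Open questions}\label{app:questions}

\begin{ques}
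In an irrational polygon, do Theorems \ref{thm:circles} and \ref{thm:rays} hold for every source?
\end{ques}

Up to time $T$, one expects a point source to behave like a disc of radius about $1/T$. For such a disc our bound on $\Gamma$ is at least of order $\log T$. This is also the number of scales available in Proposition \ref{prop:criterion}, which then gives no decay.

\begin{ques}
In an irrational polygon, can one take $\cT_p=[0,\infty)$?
\end{ques}

A positive answer for all arcs and almost every $p$ would imply that the billiard flow is mixing. As far as we know, this has not been proved for any polygon.

\begin{ques}
For smooth functions of the position alone and $n=0$, can the decay in Theorem \ref{thm:discs} be improved to a power of $T$?
\end{ques}

\end{document}
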